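# Self-dual sheaves and modularity of surface counting on Calabi–Yau fourfolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the modularity conjecture for Donaldson–Thomas invariants of two dimensional sheaves with integral support on a strict projective Calabi–Yau fourfold, under the standard topological hypothesis for orientability. No condition is imposed on the singularities of the surfaces or of the sheaves. For a surface class $\gamma$ the generating series is a vector valued modular form of weight $(\gamma^2-3)/2$. In particular the conjecture holds for all irreducible classes. The proof does not compute the invariants. Localization on a moduli space of self-dual complexes shows instead that their generating series is orthogonal to a family of weak Jacobi forms, and this forces modularity.

## 1. Introduction

Two lines of work lie behind this paper. The first is the construction of virtual cycles for sheaves on Calabi–Yau fourfolds [BJ, OT], together with the reduced cycles needed to count surfaces [BKP]. The second is S-duality, which predicts that generating series of two dimensional sheaves are modular [VW, MSW]. Diaconescu, Sheshmani and Yau [DSY] asked whether this prediction holds on fourfolds, and tested it on split rank two bundles over elliptic K3 surfaces.

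Earlier results on this question and its threefold analogue depend on a description of the sheaves being counted. The supports are a fixed smooth surface in [DSY, AKL] and K3 fibres in [GS]. For hyperplane sections of the quintic, nine invariants are matched with the predicted form in [Sh]. Such a description is not available on a general fourfold, where even a rigid surface may fail to be normal or Cohen–Macaulay. The goal of this paper is to prove modularity without one.

### 1.1. General results

Let $X$ be a smooth connected projective fourfold with a holomorphic volume form $\Omega$ and $H^1(\mathcal O_X)=H^2(\mathcal O_X)=0$. It will be assumed throughout that

$$\int_X x\cup \mathrm{Sq}^2x=0 \pmod 2\qquad\text{for all }x\in H^3(X,\mathbb Z).\tag{$*$}$$

This is the orientability condition of [JU]. It holds, for example, for complete intersections in projective space.

Fix an ample class $H$ divisible by four in $\mathrm{Pic}(X)$, and write $\deg F=\mathrm{ch}_3(F)\cdot H$. For an effective class $\gamma\in H^4(X,\mathbb Z)$, let $\mathcal B$ be the open subset of the Chow variety parametrizing integral surfaces of class $\gamma$. Let $\mathcal M_{b,n}$ be the moduli space of pure sheaves $F$ with support cycle in $\mathcal B$, $\deg F=b$ and $\chi(F)=n$. These sheaves are stable, and the support map $\pi:\mathcal M_{b,n}\to\mathcal B$ is proper.

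Let $r_\gamma$ be the rank of the form $\int\iota_\xi\iota_{\xi'}\gamma\cup\Omega$ on $H^1(T_X)$, and set

$$D=\gamma H^2,\qquad g=\tfrac12(\gamma^2-c_2\gamma),\qquad d=1-\tfrac12(\gamma^2-r_\gamma),$$

where $c_2=c_2(X)$. Given an orientation, the reduced cycle of [BKP] defines

$$DT_{b,n}=\pi_*[\mathcal M_{b,n}]^{\rm red}\in H^{BM}_{2d}(\mathcal B,\mathbb Q).$$

This class is zero unless $d$ is a nonnegative integer, which will be assumed. The generating series are

$$h_b(\tau)=\sum_{n}DT_{b,n}\;q^{\frac{b^2}{2D}-n+\frac{c_2\gamma}{24}},\qquad q=e^{2\pi i\tau}.$$

The main result is the following.

**Theorem 1.1.** *With the orientations of Section 2.3, the series $h_b$ converges on the upper half plane and depends only on $b$ modulo $D$. The vector $(h_b)$ is a weakly holomorphic modular form of weight $(\gamma^2-3)/2$. More precisely, $f_b=\eta^{-c_2\gamma}h_b$ satisfies*

$$f_b(\tau+1)=e^{\pi i b^2/D}f_b(\tau),\qquad f_b(-1/\tau)=\tau^{g-2}\sqrt{\frac{-i\tau}{D}}\sum_{b'\bmod D}e^{-2\pi i bb'/D}f_{b'}(\tau).\tag{1.1}$$

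Call $\gamma$ *irreducible* if every effective cycle of class $\gamma$ is integral. Then $\mathcal B$ is projective and the $\mathcal M_{b,n}$ are the full Gieseker moduli spaces.

**Corollary 1.2.** *(i) For irreducible $\gamma$, the generating series of reduced Donaldson–Thomas invariants, with any insertion from the Chow variety, is modular of weight $(\gamma^2-3)/2$.*

*(ii) For any $\gamma$, the vector $(h_b)$ is determined by its finitely many terms of exponent at most $(\gamma^2-3)/24$.*

For example, a plane in a sextic fourfold has $\gamma^2=21$ and $c_2\gamma=15$. The weight is $9$ and the leading exponent is $3/4$, so each $h_b$ is a multiple of $\eta^{18}$. This is the exponent $c_2(N)-e(\mathbb P^2)$ expected from [CO].

For a reducible class, the theorem describes the virtual cycle over the locus of integral surfaces. The mock modular corrections expected from the remaining cycles are not treated here.

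### 1.2. The auxiliary rank two theory

Rank two sheaves on a singular surface have no evident virtual cycle. Self-dual complexes on $X$ do have one, and those supported on a smooth surface are generically $SL_2$-bundles on it. They provide a substitute for rank two Donaldson theory which is insensitive to singularities.

After a section is added, this theory has a torus action. One fixed locus contributes zero for dimension reasons. The others are built from $\mathcal M_{b,n}$ and from zero dimensional orthogonal sheaves. The zero dimensional contributions are universal and sum to Jacobi forms.

The master space is modelled on those of Okonek–Schmitt–Teleman [OST] and Mochizuki [Mo] for smooth surfaces. The resulting relations are relatives of the sum rules of Mariño–Moore–Peradze [MMP]. The Seiberg–Witten solution used to sum the series is due to Göttsche–Nakajima–Yoshioka [GNY]. Enumerative theories of self-dual objects have been developed by Bu [Bu], and the physical picture is that of a three-brane probing an orientifold plane [BDS, BFGL].

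**Plan of the paper.** Section 2 fixes virtual cycles and orientations. Section 3 constructs the master space. Section 4 computes the zero dimensional contributions, the result being Theorem 4.4. Section 5 derives the key relation, Proposition 5.1, and proves Theorem 1.1. Two results on elliptic functions are proven in Appendix A.

## 2. Virtual cycles for orthogonal complexes

### 2.1. Orthogonal complexes

An *orthogonal complex* is a perfect complex $\mathbb V$ with a nondegenerate symmetric form $\mathbb V\cong\mathbb V^\vee$. Half the trace form is $2$-shifted symplectic on the classifying stack of such complexes. Hence their derived moduli stack $\mathfrak O$ on $X$ is $(-2)$-shifted symplectic [PTVV], with tangent complex $R\Gamma(\Lambda^2\mathbb V)[1]$.

Suppose $\mathbb V=\mathbb G\oplus\mathbb V_0\oplus\mathbb G^\vee$ is graded with weights $1,0,-1$. Then the fixed and positive parts of $\Lambda^2\mathbb V$ are

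$$\mathcal End(\mathbb G)\oplus\Lambda^2\mathbb V_0\qquad\text{and}\qquad \Lambda^2\mathbb G\oplus(\mathbb G\otimes\mathbb V_0).\tag{2.1}$$

A zero dimensional sheaf $T$ is *orthogonal* if $H^0(T)$ carries a nondegenerate symmetric form for which functions act self-adjointly. Equivalently, $T[-2]$ is an orthogonal complex. Those of length $k$ have virtual dimension $4k$. They are unobstructed when supported at $k$ distinct points.

### 2.2. Virtual cycles

Homology has rational coefficients. Let $\mathfrak X$ be the truncation of an oriented $(-2)$-shifted symplectic stack. Let $N\to\mathfrak X$ be smooth, representable and equivariant for a torus $\mathbf T$ preserving the form. Assume that $N$ is a separated Deligne–Mumford stack and that $[N/\mathbf T]$ has the resolution property.

Following [BKLT, Section 2], pass to an equivariant affine bundle $N'\to N$ without higher coherent cohomology. There the tangent complex of $\mathfrak X$ has a self-dual resolution $[C\to B\to Q\to B^\vee\to C^\vee]$. With $B'=(B\oplus T_{N'/\mathfrak X})/C$, the complex $[B'\to Q\to B'^\vee]$ gives a symmetric obstruction theory on $N'$. Its cone is isotropic by the Darboux theorem [BBBJ], and its virtual cycle descends to a class $[N]^{\rm vir}$.

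The following properties will be used [OT, Pa, BKLT].

* **(V1)** The construction commutes with smooth pullback and with products. Its relative version commutes with base change.
* **(V2)** If $\mathcal N^+$ is the positive weight part of the tangent complex of $\mathfrak X$, then
$$[N]^{\rm vir}=\iota_*\frac{[N^{\mathbf T}]^{\rm vir}}{e(T^{\rm mov}_{N/\mathfrak X})\,e(\mathcal N^+)},$$
where the fixed locus has the orientation induced by $\mathcal N^+$.
* **(V3)** Suppose two GIT quotients are separated by a wall on which stabilizers have dimension at most one. Their integrals differ by a multiple of the residue, in the weight of the stabilizer, of the corresponding fixed point term in (V2).

Property (V3) is (V2) for the master space of the wall. The statements in [BKLT] concern algebraic spaces. Finite stabilizers are removed by passing to the space of embeddings of a faithful vector bundle into a representation of $\mathbf T$ containing each relevant weight with large multiplicity.

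Choose a complement $V_\gamma\subset H^1(T_X)$ to the radical of the form in Section 1.1, and orient it. Contraction with the Atiyah class embeds $V_\gamma\otimes\mathcal O$ as a nondegenerate summand of the obstruction theory. The reduced theory is its orthogonal complement [BKP, Appendix B]. It is an obstruction theory because semiregularity annihilates obstructions [Pr], so (V1)–(V3) apply to it.

The same reduction applies to orthogonal complexes with $\mathrm{ch}_2=M^2-2\gamma$, where $M$ is a divisor. Indeed their Atiyah class is skew-adjoint, and $M^2$ does not affect the form since $H^2(\mathcal O_X)=0$. The contraction vanishes on a zero dimensional summand, since its support lies in an affine open set. From now on all cycles involving $\gamma$ are reduced.

### 2.3. Orientations

The orientation cover of $\mathfrak O$ depends only on the underlying family of $KO$-classes. To see this, choose a self-dual locally free resolution of $\mathbb V$ and scale its differential to zero. Then $\Lambda^2\mathbb V$ becomes the sum of an orthogonal bundle and a hyperbolic complex. The latter is oriented by its isotropic half. For the former, Hodge theory identifies cohomology, with its Serre pairing, with the complexified index of the real Dirac operator, as in [CL, CGJ].

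A complex supported in complex codimension at least two defines a map $X\to B\mathrm{Spin}$. By [JU, Theorem 1.3(b)], condition $(*)$ implies that the adjoint Dirac index is orientable on the space of connections of every $\mathrm{Spin}(2m)$-bundle. Thus each component $x$ of $\mathrm{Map}(X,B\mathrm{Spin})$ has an orientation $o(x)$.

Let $\mathrm{pt}$ be the class of an orthogonal sheaf of length one. It has infinite order and comes from a generator of $\pi_8(B\mathrm{Spin})$. Give it the complex orientation of $X$, and choose the other orientations so that

$$o(x+\mathrm{pt})=o(x)\,o(\mathrm{pt}).\tag{2.2}$$

Here the cross term is a fibre of $x$, which is oriented.

For a component $v$ of $\mathrm{Map}(X,BSU)$, define $o(v)$ from $o(v+v^\vee)$ using the isotropic summand $\Lambda^2v$ in (2.1). Taking $v$ to be the class of $F[-1]$ orients $\mathcal M_{b,n}$.

**Lemma 2.1.** *Tensoring by $\mathcal O(H)$ preserves these orientations on the spaces $\mathcal M_{b,n}$. In particular $h_{b+D}=h_b$.*

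*Proof.* Write $\mathcal O(H)=L^4$, and let $\sigma(v)=\pm1$ compare $o(v)$ with $o(v\otimes L)$. Suppose $v'$ is supported on a curve. Since $\pi_6(B\mathrm{Spin})=\pi_7(B\mathrm{Spin})=0$, the class $v'+v'^\vee$ is a multiple of $\mathrm{pt}$. By (2.2), $o(v+v')$ is then the product of $o(v)$ and $o(v')$, with the cross term oriented by $v\otimes v'^\vee$. This product commutes with tensoring by $L$, so $\sigma(v+v')=\sigma(v)\sigma(v')$.

Put $v'=v(L-1)$ and $v''=v(L-1)^2$. Then
$$\prod_{j=0}^3\sigma(vL^j)=\sigma(v)^4\sigma(v')^6\sigma(v'')^4=1.$$
Finally, $b^2/2D-n$ is unchanged by the twist. $\square$

## 3. The moduli space of self-dual pairs

### 3.1. Semistable pairs

Let $\mathcal P$ be the tilt of the category of sheaves of dimension at most two which places zero dimensional sheaves in degree one. Objects $T[-1]$ with $\dim T=0$ are called *punctual*. An object of $\mathcal P$ supported on a curve has nonnegative degree, and has degree zero only if it is punctual.

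Let $\mathcal A\subset\mathcal P$ consist of the objects $E$ with $\mathcal H^0(E)$ zero or pure of dimension two. It is closed under subobjects and extensions, and $\mathbb DE=E^\vee[2]$ is an exact duality on it.

A *self-dual object* is an object $E\in\mathcal A$ with an orthogonal structure on $\mathbb E=E[-1]$. At the generic point of a surface, $E$ is a symplectic vector space over a coefficient field, on which functions act self-adjointly. Its length there is therefore even. If the length is two, functions act by scalars. Hence it is an open condition that the support cycle be $2S$ with $S\in\mathcal B$, and $E$ is then generically a rank two symplectic bundle on $S$. Only such objects are considered below, and rank means generic rank on $S$.

Choose $b_0\geq0$ with $\deg\mathcal O_S\geq-b_0$ for all $S\in\mathcal B$. For $E_1\in\mathcal A$ of rank one, duality gives

$$H^0(E_1)\neq0\ \Rightarrow\ \deg E_1\geq-b_0,\qquad H^2(E_1)\neq0\ \Rightarrow\ \deg E_1\leq b_0.\tag{3.1}$$

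Let $M=pH$ with $pD>b_0$. A *pair* is a self-dual object $E$ with a section $s\in H^0(E(M))$, possibly zero. It is *semistable* if every rank one subsheaf of $\mathcal H^0(E)$ which generically contains $s$ has degree at most zero. This condition is constructible and its failure specializes, so it is open.

Let $\mathfrak P_\kappa$ be the stack of semistable pairs with $\chi(E)=-\kappa$. The torus $\mathbf T=\mathbb C^\times$ scales $s$. Its equivariant parameter is denoted by $m$.

**Lemma 3.1.** *The stack $[\mathfrak P_\kappa/\mathbf T]$ is of finite type, has affine diagonal and has the resolution property. There is a vector bundle $W$ on $X$ such that $R\Gamma(E\otimes W)=\mathcal V(E)[-1]$, where $\mathcal V$ is a vector bundle which is nonzero on every nonzero summand of $E$.*

*Proof.* If a saturated rank one subsheaf does not contain $s$, then (3.1) bounds the degree of the quotient from below. Thus the sheaves $\mathcal H^0(E)$ have bounded maximal slope, fixed degree and $\chi\geq-\kappa$. They form a bounded family by [La, Theorem 4.4], and this bounds the length of $\mathcal H^1(E)$. The diagonal is affine because negative Ext groups vanish.

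Let $W$ be the cohomology of the self-dual monad $\mathcal O(-lH)\to\mathcal O^6\to\mathcal O(lH)$ given by six general sections, with $l\gg0$. Let $F$ run over a bounded family of Cohen–Macaulay two dimensional sheaves. Then $H^0(F\otimes W)$ is the kernel of $H^0(F)^6\to H^0(F(lH))$. A given nonzero vector lies in this kernel only on a locus of sections whose codimension tends to infinity with $l$. So the kernel vanishes for all $F$ at once.

Passing to Cohen–Macaulay hulls and using duality gives $H^0=H^2=0$ for both $E\otimes W$ and $\mathcal H^0(E)\otimes W$. The ranks are positive by Riemann–Roch.

The evaluation map $\mathcal V(E)\otimes W^\vee[-1]\to E$ is now surjective on $\mathcal H^1$. Hence $E$ is functorially a two term complex of sheaves $[K\to\mathcal V(E)\otimes W^\vee]$. Bounded stacks of such maps have the resolution property, by the Quot construction. The morphism from our stack to one of them is a section of the cone morphism over an open substack, and so it is quasi-affine. Adding the form and the section is an affine morphism. $\square$

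The same $W$ can be chosen for any finite collection of bounded families in $\mathcal A$.

### 3.2. Properness

**Proposition 3.2.** *The stack $\mathfrak P_\kappa$ has a good moduli space which is proper over $\mathcal B$. The same holds for the stack of rank one objects of $\mathcal A$ with fixed degree and Euler characteristic.*

*Proof.* By [AHLH, Theorem A] it suffices to prove $\Theta$-reductivity, S-completeness and the existence of limits.

Let $R$ be a discrete valuation ring with uniformizer $\varpi$ and fraction field $K$. Let $\mathcal P_R$ be the tilt of $\mathrm{Coh}(X_R)$ which places sheaves finite over $R$ in degree one. A family with fibres in $\mathcal A$ is a $\varpi$-torsion free object of $\mathcal P_R$.

Every object $Q\in\mathcal P_R$ has a maximal $\varpi$-power torsion subobject. Indeed, once the torsion of $\mathcal H^0(Q)$ is removed, such subobjects have the form $T[-1]$ with $T\subset\bigoplus_xH^1_x(Q)$, the sum being over closed points. This module has finite length, because $\mathcal H^0(Q)$ has no associated points of dimension at most one.

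Forms and sections are represented by affine schemes, so they extend across codimension two on a regular base. Thus only the underlying objects need to be extended.

*$\Theta$-reductivity.* Consider a family over $R$ and a self-dual filtration of its generic fibre with semistable associated graded. Each step has degree zero, and each step of rank one contains $s$. Extend the steps with torsion free quotients. On the special fibre they are subobjects of degree zero.

Their quotients lie in $\mathcal A$. Otherwise saturation would increase the degree. This is impossible in ranks zero and two, and contradicts semistability in rank one. The associated graded pair either agrees with the special fibre away from finitely many points, or has two rank one summands of degree zero. It is semistable in both cases.

*S-completeness.* Let $L_1,L_2$ be two extensions of the same generic fibre. The objects $L_1\cap\varpi^jL_2$ define a flat family on
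$$\overline{ST}_R=[\,\mathrm{Spec}\,R[x,y]/(xy-\varpi)\,/\,\mathbb G_m].$$
They induce opposite filtrations of $L_1/\varpi$ and $L_2/\varpi$ with the same graded pieces. Complementary steps therefore have opposite degrees.

Steps of rank zero are punctual, so steps of ranks zero and two have degree zero. At the generic point of the special surface the two symplectic lattices are $\langle e,f\rangle$ and $\langle\varpi^ie,\varpi^{-i}f\rangle$. Since $s$ belongs to both, every step of rank one generically contains $s$. Semistability on both sides forces its degree to vanish. As before, the central fibre lies in $\mathcal A$ and is semistable.

*Existence of limits.* Suppose the support of a pair over $K$ has a limit $S_0\in\mathcal B$. Apply Langton's procedure [HL, Theorem 2.B.1] to $\mathcal H^0(E_K)$, using only subsheaves generically invariant under $\vartheta=\langle s,\cdot\rangle s$. Its modifications keep $\vartheta$ integral, and its termination proof is unchanged.

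After adjoining $\sqrt\varpi$ and rescaling, the resulting lattice at the generic point of $S_0$ is self-dual. Integrality of $\vartheta$ then means integrality of $s$. A line in the special fibre is $\vartheta$-invariant exactly when it contains $s$. Extending $\mathcal H^1(E_K)$ flatly and clearing the denominator of the extension class gives a family $L$ in $\mathcal A$ with this lattice.

The families $L$ and $\mathbb DL$ agree at the generic point of $S_0$. The preceding construction joins them by a family on $\overline{ST}_R$, whose filtrations have no steps of rank one. Duality exchanges $x$ and $y$. The restriction to $x=y=\sqrt\varpi$ is the required self-dual limit.

For rank one objects the same arguments apply, with only punctual subobjects and quotients. $\square$

### 3.3. Obstruction theory

The section $s\in\mathrm{Ext}^1(\mathcal O(-M),\mathbb E)$ defines an orthogonal complex $\mathbb V$ with a self-dual filtration. Its graded pieces are $\mathcal O(M)$, $\mathbb E$ and $\mathcal O(-M)$.

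**Lemma 3.3.** *The morphism $[\mathfrak P_\kappa/\mathbf T]\to\mathfrak O$, $(E,s)\mapsto\mathbb V$, is étale on classical truncations.*

*Proof.* Since $H^1(\mathcal O_X)=0$, the source is the stack of filtered orthogonal complexes of this type. Their deformations are governed by $\mathfrak p\to\Lambda^2\mathbb V$, whose cone is $\mathbb E(-M)$. Along a small extension of Artin rings, the filtration therefore has at most one lift to a given lift of $\mathbb V$. The obstruction lies in $H^0(E(-M))$.

If $s=0$, this group vanishes by semistability and the inequality $pD>b_0$.

If $s\neq0$, purity allows the obstruction to be tested on a small affine open set where $S$ is smooth, $E$ is a bundle on $S$ and $s$ is nowhere zero. There a pair deforms as a bundle with a section on a deformation of $S$, so some filtered lift exists. The obstruction thus comes from $H^1(\Lambda^2\mathbb V)$ and is killed by the connecting map
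$$E(-M)\longrightarrow\mathcal H^2(\mathfrak p)=\mathrm{Sym}^2_SE.$$
This map is multiplication by $s$, which is injective. $\square$

Orient $\mathfrak P_\kappa$ by scaling $s$ to zero and using $o(\mathbb E)$, together with the isotropic summands $R\Gamma(\mathbb E(M))$ and $H^0(\mathcal O_X)$.

### 3.4. Flags

Positive dimensional stabilizers are removed by flags, as in [Mo]. Let $r=\mathrm{rk}\,\mathcal V$. Polarize the full flag bundle of $\mathcal V$ by the weights $\lambda_i=3^{-i}$.

For a subobject $I$, let $w(I)$ be the sum of the $\lambda_i$ at which the induced flag on $\mathcal V(I)$ jumps. The Hilbert–Mumford weight of a filtration $I\subset I^\perp\subset E$ is $w(I)+w(I^\perp)-w(E)$. This is a nonempty signed sum of distinct $\lambda_i$, so it is nonzero and has the sign of its first term.

Therefore the GIT quotient $N_\kappa$, relative to the good moduli space, is a Deligne–Mumford stack proper over $\mathcal B$. Set

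$$[N_\kappa]=\frac1{r!}\,e(T_{\rm Fl})\cap[N_\kappa]^{\rm vir},\tag{3.2}$$

where $T_{\rm Fl}$ is the relative tangent bundle of the flag bundle. The same notation is used for all flagged spaces below.

If an object is graded, the split flags form a disjoint union of products of flag varieties, indexed by shuffles. Stability of a split flag can be tested on graded subobjects. In a localization formula, the moving part of $e(T_{\rm Fl})$ cancels the normal bundle of the split flags. The factorials in (3.2) then turn the sum over shuffles into an average.

For a rank one object $E_1\in\mathcal A$, take flags in $\mathcal V(E_1)$ and $\mathcal V(\mathbb DE_1)$ with generic decreasing weights $\lambda^+$ and $\lambda^-$. The weight of a subobject or quotient is its $\lambda^+$-weight minus the $\lambda^-$-weight of its dual. Call $E_1$ *stable* if nonzero punctual subobjects have negative weight and nonzero punctual quotients have positive weight.

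This is a GIT condition, the weight of the scalars being cancelled by a power of $\det R\Gamma(E_1|_{H\cap H})$. Let $N^{\lambda}_{b,n}$ be the quotient, with the scalars removed.

**Lemma 3.4.** *One has $\pi_*[N^\lambda_{b,n}]=DT_{b,n}$ for every generic $\lambda$. Moreover $DT_{-b,n}=(-1)^gDT_{b,n}$.*

*Proof.* On a generic wall the closed strictly semistable objects are $E'\oplus T[-1]$, with both flagged summands stable. After the flag factors cancel, the term in (V3) is the residue of $1/e(R\mathrm{Hom}(E',T[-1]))$. This complex has rank zero, so the residue is its first Chern class up to sign. That class vanishes by Grothendieck–Riemann–Roch, since $\mathrm{ch}(E')$ starts in degree two and $\mathrm{ch}(T)$ in degree four.

For $\lambda^+\ll\lambda^-$, stability says that $E_1$ is a sheaf, and integration over the flags gives $DT_{b,n}$. For $\lambda^+\gg\lambda^-$ it says that $\mathbb DE_1$ is a sheaf. The two orientations are defined by opposite isotropic summands, whose rank is given by

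$$\chi(\mathrm{Sym}^2E_1)=\tfrac12\big(\chi(E_1\otimes E_1)+\chi(\psi^2E_1)\big)=8n+g.\tag{3.3}$$

Here the symmetric square is derived and $\psi^2$ is the Adams operation. The orientations thus differ by $(-1)^g$. $\square$

## 4. Zero dimensional contributions and universality

### 4.1. Universality

Let $O_k$ be the flagged space of orthogonal sheaves $T$ of length $k$, with $\mathcal V=H^0(T\otimes W)$ and weights $3^{-i}$. Any subsequence of these weights defines the same stability. The space $O_k$ is proper over $\mathrm{Sym}^kX$.

In local volume preserving coordinates, $T$ is given by four commuting symmetric matrices $B_i$. The Koszul resolution identifies the obstruction theory with that of the isotropic section $([B_i,B_j])$. The three equations $[B_1,B_j]$ give an isotropic half, which induces the complex orientation on the locus of distinct points. The fibres of the stack over $\mathrm{Sym}^kX$ are connected and meet the closure of that locus. These local orientations therefore glue to the orientation of (2.2).

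**Lemma 4.1.** *There are universal series $\Phi_k$ in the Chern classes of $T_X$ and $W$ and the Chern character of $\mathbb G$ with the following property. For every family $\mathbb G$ of perfect complexes with nonzero torus weights, and every even class $y\in H^*(X)$,*

$$\sum_k(-\Lambda)^k\int_{[O_k]}e\big(R\Gamma(\mathbb G\otimes T)\big)\,e^{\sum_i y(x_i)}=\exp\int_X\Phi(\Lambda e^{y}),\qquad \Phi(\Lambda)=\sum_{k\geq1}\frac{(-\Lambda)^k}{k!}\Phi_k .\tag{4.1}$$

*Here $\sum x_i$ is the cycle of $T$. The same formula holds equivariantly on $\mathbb C^4$.*

*Proof.* The argument follows Kazarian's method [Ka]. It suffices to treat families over smooth varieties, to write $\mathbb G$ in terms of vector bundles $G_j$, and to work in a bounded range of degrees.

A *datum* is a smooth quasi-projective family of fourfolds $\mathcal X\to Z$ over a smooth base, with a relative volume form, bundles $W,G_j$ and $k$ sections. Push the relative version of $e(R\Gamma(\mathbb G\otimes T))\cap[O_k]$ to the relative symmetric product, which is a rational homology manifold. Pulling back by the sections gives a class $c\in H^*(Z)$.

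By (V1), $c$ commutes with base change and depends only on an étale neighbourhood of the union $\Sigma$ of the sections. If the sections fall into two groups with disjoint images, then $c$ is the product of the two classes. Indeed $\mathcal V$ then splits, and the resulting vector field on the flag bundle localizes $e(T_{\rm Fl})$ to the split flags.

There is a universal datum in the given range of degrees. Let $Y$ be a smooth affine variety of large dimension, with trivial tangent bundle, which approximates the product of $BSL$ with the classifying spaces of $W$ and the $G_j$. Let $Q$ represent the tautological class of $BSL$ and have rank $\dim Y-4$. Let $\Gamma\subset H^0(Y,Q)$ be a large finite dimensional subspace which separates first order jets at any $k$ points. The regular zeros of sections form a smooth family $\mathcal Y\to\Gamma$ with a volume form. Its $k$-th fibre power $\mathcal U$ is the base of a datum.

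Any given datum is induced from one of this kind. First make $Z$ affine by passing to an affine bundle. Lift $\Sigma$ to an affine bundle over $\mathcal X$ with affine total space, and take a transverse slice through the lift. This replaces $\mathcal X$ by an affine étale neighbourhood of $\Sigma$. Next embed $\mathcal X$ in $Z\times Y$ so as to classify $W$, the $G_j$ and the stable normal bundle. The normal bundle is then isomorphic to $Q$. Thus $\mathcal X$ is open in the zero locus of a family of sections of $Q$. Rescaling a trivial summand of $Q$ matches the volume forms.

Stratify $\mathcal U$ by coincidences among the $k$ points. In the given range, a stratum with $j$ distinct points has the cohomology of $(BSL_4\times\prod BGL)^j$. Its normal Euler class is a monomial in the classes $c_4$, and is not a zero divisor. Hence the Gysin sequences split, and a class on any open union of strata is determined by its restrictions to the strata. Multiplicativity and induction on $k$ now give

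$$c=\sum_{\{1,\dots,k\}=\sqcup I}\ \prod_I\Delta_{I*}\Phi_{|I|},$$

where $\Delta_I$ is a partial diagonal. Here $\Phi_k$ is defined by the remainder, which is supported on the small diagonal. It is determined by the equivariant theory of $\mathbb C^4$, and so it is independent of all choices. Integration over $X^k$ and division by $k!$ give (4.1). $\square$

Take $\mathbb G=e^m\mathcal O(-M)-e^aF$, where $F$ is supported in codimension two and $a,m$ are independent weights. Euler classes involving $F$ are expanded in $a^{-1}$. The series $\Phi_k$ has total degree $4-3k$. Since it is polynomial for $F=0$,

$$\Phi|_{F=0}=-\tfrac12\Lambda(m-M).\tag{4.2}$$

### 4.2. The rank two instanton series

Let $M(2,k)$ be the moduli space of framed rank two sheaves on $\mathbb P^2$. Let $V$ be its tautological rank $k$ bundle, twisted by $K_{\mathbb C^2}^{1/2}$. With framing weights $\pm a$, set

$$\mathsf Z=\sum_k\Lambda^k\int_{M(2,k)}e(V\otimes e^m)=1+\frac{2\Lambda m}{\varepsilon_1\varepsilon_2((\varepsilon_1+\varepsilon_2)^2-4a^2)}+\cdots.$$

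Write $\varphi=\prod(1-q^n)$ and $\Delta=q\varphi^{24}$. Put

$$\zeta_0=\frac{\Lambda(m+a)}{(2a)^4},\qquad \bar\zeta_0=\frac{\Lambda(m-a)}{(2a)^4},\qquad q_0=\zeta_0\bar\zeta_0,$$

where the bar is only a label. The following result is obtained from the blow-up formula in [GNY], where the present $\Lambda$ is denoted by $\Lambda^3$.

**Theorem 4.2** (Göttsche–Nakajima–Yoshioka). *One has*
$$\varepsilon_1\varepsilon_2\log\mathsf Z=\mathsf F+\varepsilon_1\varepsilon_2\mathsf A+\tfrac13(\varepsilon_1^2+\varepsilon_2^2)\mathsf B+O(\varepsilon^3).$$
*Define $u=a^2-\Lambda\partial_\Lambda\mathsf F$, $\rho=\partial u/\partial a$ and $q=q_0e^{-\mathsf F_{aa}}$. Then the curve*
$$y^2=4x^3+4ux^2+4\Lambda mx+\Lambda^2\tag{4.3}$$
*has Weierstrass invariants $\rho^4E_4(q)/12$ and $-\rho^6E_6(q)/216$. Moreover*
$$e^{2\mathsf A}=\rho/2a,\qquad e^{8\mathsf B}=(\rho/2a)^{12}\Delta/q_0.\tag{4.4}$$

The link with orthogonal sheaves is an orthogonal version of the equations of [Ne]; compare [NS]. Let $V$ be a quadratic space of dimension $k$ and let $\mathbb C^2$ be symplectic. Consider self-adjoint operators $B_1,\dots,B_4$ on $V$ and a map $I:\mathbb C^2\to V$ satisfying

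$$[B_1,B_2]+II^\dagger=0,\qquad [B_i,B_j]=0\ \text{ for the other pairs},\qquad B_3I=B_4I=0.\tag{4.5}$$

These equations form an isotropic section. Indeed, the square of the first six is a multiple of $\mathrm{tr}(II^\dagger[B_3,B_4])$, which is cancelled by the pairing of $B_3I$ with $B_4I$. Orient it by the half containing the equations for $[B_1,B_j]$ and $B_3I$.

Give $B_i$ the weight $\varepsilon_i$, where $\sum\varepsilon_i=0$, and give $I$ the weights $\pm a+(\varepsilon_1+\varepsilon_2)/2$. Let $\widetilde O_k$ be the flagged quotient of (4.5) by $O(V)$, where $W$ is any representation of an auxiliary torus. Set

$$\widetilde{\mathsf Z}=\sum_k(-\Lambda)^k\int_{[\widetilde O_k]}e(V\otimes e^m).$$

**Proposition 4.3.** *As $\varepsilon_3\to\infty$ with $\varepsilon_1,\varepsilon_2$ fixed, $\widetilde{\mathsf Z}$ tends to $\mathsf Z$. This limit commutes with expansion in $a^{-1}$.*

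*Proof.* The operators $B_3,B_4$ kill the subspace generated by $I$. A closed orbit is therefore the sum of a regular instanton on $\mathbb C^2$ and points of $\mathbb C^4$. Hence the affine quotient is finite over $M_0(2,k)\times\mathrm{Sym}^k\mathbb C^2$, where $M_0$ is the Uhlenbeck space. Each linear factor of a denominator thus involves only the $\varepsilon_i$, or only $a,\varepsilon_1,\varepsilon_2$. This proves the second claim.

Localize with respect to the torus acting on $B_3,B_4$ with weights $1,-1$. A fixed point has a self-dual grading of $V$, with pieces of dimensions $k_j$. If $y$ is the basic character, the half tangent class minus the inserted bundle is
$$(\mathrm{Sym}^2V-\Lambda^2V)(2+y+y^{-1})+V-2yV.$$
Its rank is $3k$, and its fixed part has rank $3k_0+2k_{1/2}-2k_1$. The contribution therefore tends to zero unless $k_0=k$. In that case $B_3=B_4=0$ and the moving factor tends to $(-1)^k$.

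It remains to compare the integral of $e(V\otimes e^m)$ on the flagged quotient of $[B_1,B_2]+II^\dagger=0$ with the integral on $M(2,k)$. Both spaces are proper over $M_0(2,k)$. Apart from the flags, both are isomorphic to it over the regular locus, since a framed $SL_2$-bundle has a unique compatible symplectic structure.

Let $P$ be the space of pairs of noncommutative polynomials in two variables of degree at most $k$. On the product of either space with $P$, the vector $p_1(B)I(e_1)+p_2(B)I(e_2)$ is a section of $V\otimes e^m$. It is equivariant for a suitable action on $P$. Push its localized Euler class to $M_0(2,k)\times P$, obtaining a class of dimension $3k+\dim P$.

Over the regular locus the section is transverse, and the two classes agree. Over the stratum with $j>0$ point instantons, the section must vanish on the regular part, which has rank $k-j$. The support there has dimension at most
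$$4(k-j)+2j-(k-j)+\dim P<3k+\dim P.$$
So the two classes are equal. $\square$

### 4.3. The universal series

**Theorem 4.4.** *Write $\gamma=\mathrm{ch}_2(F)$ and $\beta=\mathrm{ch}_3(F)$. The part of $\Phi$ of cohomological degree two is $\gamma\mathsf F$. The part of degree four is*

$$\Big(\mathrm{ch}_4(F)+\frac{c_2\gamma}{24}\Big)\mathsf F_{aa}-\beta M\,\mathsf F_{am}+\frac{\gamma M^2}2\mathsf F_{mm}+\gamma^2\mathsf A-\frac{c_2\gamma}3\mathsf B.\tag{4.6}$$

*Proof.* Localize $\widetilde{\mathsf Z}$ with respect to $a$. Stability forces $V=V_1\oplus V_0\oplus V_1^\vee$, since any further weight would give a positive dimensional stabilizer. The summand $V_0$ gives a space $O_k$. The summand $V_1$ gives the $GL_n$ version of (4.5), with one framing vector and one covector, flagged as in Lemma 3.4.

The factor involving $V_0$ is $e(R\Gamma(\mathbb G\otimes T))$, where
$$\mathrm{ch}(F)=4\sinh\tfrac{\varepsilon_3}2\sinh\tfrac{\varepsilon_4}2-e^{-a}\,\mathrm{ch}(V_1)\,\mathrm{ch}(\mathcal O_0).$$
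No sign arises, because the part of the half tangent class which has to be dualized has rank zero.

Twist by replacing $a$ with $a+\xi$ and $m$ with $m-M$. Regard $\xi$, $M$ and the weights of $W$ as being of order $\varepsilon$. Let $O(\varepsilon)$ denote terms of positive homogeneous degree in all these variables.

The remaining moving part has rank $4n$ in each of the weights $\pm2a$. Together with the insertion it contributes $q_0^n(1+O(\varepsilon))$. Let $\mathsf f$ be the coefficient of $\mathrm{ch}_4(F)$ in $\Phi$. By Lemma 4.1, the term with $V_1$ in $\mathrm{ch}(F)$ multiplies the $V_0$-series by $e^{-n\mathsf f}(1+O(\varepsilon))$.

The $GL_n$ space has virtual dimension zero after (3.2). The integral of $1$ on it is independent of the flag weights, by the proof of Lemma 3.4. In the cyclic chamber it equals $\int_{\mathrm{Hilb}^n\mathbb C^2}e(T\otimes e^{\varepsilon_3})$, the sign being fixed by the leading power of $\varepsilon_3$. By [CO], these integrals have generating series $\varphi^{\varepsilon_3\varepsilon_4/\varepsilon_1\varepsilon_2-1}$. Consequently

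$$\log\widetilde{\mathsf Z}=\frac{\Phi}{\varepsilon_1\varepsilon_2\varepsilon_3\varepsilon_4}+\Big(\frac{\varepsilon_3\varepsilon_4}{\varepsilon_1\varepsilon_2}-1\Big)\log\varphi(q_0e^{-\mathsf f})+O(\varepsilon),\tag{4.7}$$

where $\Phi$ is evaluated at

$$\gamma=\varepsilon_3\varepsilon_4,\qquad\beta=\gamma\xi,\qquad \mathrm{ch}_4=\gamma\Big(\frac{\xi^2}2+\frac{\varepsilon_3^2+\varepsilon_4^2}{24}\Big),\qquad c_2=-\frac12\sum\varepsilon_i^2.\tag{4.8}$$

The contribution of (4.2) tends to zero as $\varepsilon_3\to\infty$. Every other term of $\Phi$ is divisible by $\varepsilon_3\varepsilon_4$. The rest of (4.7), modulo $O(\varepsilon)$, is therefore $(\varepsilon_1\varepsilon_2)^{-1}$ times a polynomial of degree at most two. By Proposition 4.3 this polynomial has a limit. So it is independent of $\varepsilon_3$ and equals the Taylor polynomial of $\varepsilon_1\varepsilon_2\log\mathsf Z(a+\xi,m-M)$.

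The monomials of degree at most four which involve $F$ remain linearly independent under (4.8). Their coefficients are thus determined. The terms in $\xi$ and $M$ give the derivatives of $\mathsf F$ in (4.6), and in particular $\mathsf f=\mathsf F_{aa}$. No term involves $W$.

Finally put $\xi=M=0$ and $\epsilon=\varepsilon_1\varepsilon_2-\varepsilon_3\varepsilon_4$. Substituting (4.6) in (4.7) and multiplying by $\varepsilon_1\varepsilon_2$ gives
$$\epsilon\Big(\frac{\mathsf F_{aa}}{24}+\frac{\mathsf B}3-\log\varphi\Big)+\varepsilon_3\varepsilon_4\mathsf A+\frac{\varepsilon_1^2+\varepsilon_2^2}3\mathsf B.$$
The bracket equals $\mathsf A$ by (4.4), so this agrees with Theorem 4.2. $\square$

## 5. Localization and modularity

Fix $\alpha\in H^{2d}_c(\mathcal B,\mathbb Q)$. In this section $DT_{b,n}$ and $f_b$ denote their pairings with $\alpha$.

### 5.1. Fixed loci

The $\mathbf T$-fixed locus of $N_\kappa$ has components of two types.

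*Type I.* Here $s=0$. As in (3.3), one has $\chi(\mathrm{Sym}^2E)=-8\kappa+\gamma^2+2g$. After (3.2), the virtual dimension is therefore

$$\tfrac12\big(r_\gamma-\chi(\mathrm{Sym}^2E)\big)=4\kappa-g-1+d.\tag{5.1}$$

*Type II.* Here $s\neq0$, and $E$ is graded with $s$ in weight one. The weights $\pm1$ account for the whole rank. Any other nonzero weight would give a positive dimensional stabilizer. Thus

$$E=E_1\oplus T[-1]\oplus\mathbb DE_1,\qquad \mathbb V=\mathbb G\oplus T[-2]\oplus\mathbb G^\vee,\qquad\mathbb G=[\mathcal O(-M)\xrightarrow{s}E_1],$$

where $E_1$ has rank one and $T$ has length $k=\kappa+2\chi(E_1)$. Semistability says $\deg E_1\leq0$.

Testing graded subobjects shows that the split flag is stable exactly when $T$ and $E_1$ are stable, with one further condition if $\deg E_1=0$. In that case the Hilbert–Mumford weight of $E_1$ itself must be negative. This holds for exactly half of the shuffles.

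Each type II component is thus a product $P\times O_k$, where $P$ parametrizes stable flagged objects $E_1$ with a nonzero section. The class $[P]$ has dimension $d+\chi(E_1(M))-1$. By (2.1) and (V2), the component contributes

$$(-1)^{\chi(E_1(-M))+k}\;e\big(R\Gamma(\Lambda^2\mathbb G)\big)\,e\big(R\Gamma(\mathbb G\otimes T)\big)\cap\big([P]\times[O_k]\big).\tag{5.2}$$

The orientations of the two factors are those of Section 2.3, by (2.2). The sign appears because the summands $\mathbb DE_1(M)$ and $T(M)$, which were used to orient $\mathfrak P_\kappa$, have negative weight.

### 5.2. The residue relation

Write the theta decomposition of a Jacobi form of index $t$ as
$$\phi=\sum_{r\in\mathbb Z}\phi_r(\tau)\,q^{r^2/4t}\zeta^r,\qquad \phi_{r+2t}=\phi_r.$$
Let $\mathrm{CT}$ denote the constant term. Choose $n_0\geq1$ bounding the Euler characteristics of all rank one objects of degree between $-b_0$ and $b_0$, and put $N=2n_0$. These numbers do not depend on $p$.

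**Proposition 5.1.** *Let $pD>b_0$, and let $\phi$ be a weak Jacobi form of weight $-8-g-12N$ and index $2p^2D$. Then*

$$\sum_{b\bmod 2pD}\mathrm{CT}\big[\Delta^{N+1}f_b\,\phi_{2pb}\big]=0.\tag{5.3}$$

*Proof.* The notation of Appendix A will be used. Give $u,\Lambda m,\Lambda$ the weights $2,4,3$, and note that $\gamma M^2=p^2D$. There is a polynomial $Q$ of weight $4\gamma M^2-8-g$ such that
$$\Delta^N\phi=\theta^{4\gamma M^2}Q(3\wp,\wp''/2,\wp').$$
It is divisible by the $N$-th power of the discriminant $\delta(u,\Lambda m,\Lambda)=\rho^{12}\Delta$ of (4.3).

On $N_\kappa$ consider the degree two class $\mathbf u=D^{-1}\int_X\mathrm{ch}_4(E)H^2$. Form the series
$$\Xi(x)=e^{\Lambda mx^2H^4/4D^2}\sum_\kappa\Lambda^\kappa\int_{[N_\kappa]}\alpha\,e^{x\mathbf u},$$
and let $\mathcal R$ be the coefficient of $m^{-1}\Lambda^{\gamma M^2-2}$ in $Q(\partial_x,\Lambda m,\Lambda)\Xi|_{x=0}$.

Only finitely many $\kappa$ occur, so one bundle $W$ serves for all of them and for their rank one summands. Since $N_\kappa$ is proper over $\mathcal B$, the integrals are polynomial in $m$. Hence $\mathcal R=0$. It remains to compute $\mathcal R$ by localization.

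*Step 1: type I components contribute zero.* The number $\mathcal R$ is a combination of the terms given by monomials $\mathbf u^i(\Lambda m)^l\Lambda^j$ with $i,l,j\geq0$, where
$$2i+4l+3j=4\gamma M^2-8-g,\qquad \kappa=\gamma M^2-2-l-j.$$
It follows that $4\kappa-g=2i-j$. On the type I locus $\alpha\mathbf u^i$ is independent of $m$, and its degree $d+2i$ exceeds (5.1).

*Step 2: summation over $T$.* On a type II component, $T$ contributes $-D^{-1}\sum H^2(x_i)$ to $\mathbf u$. So Lemma 4.1 applies with $y=-xH^2/D$. The contribution of (4.2) cancels the prefactor of $\Xi$.

Write $E_1=e^aF$. By Theorem 4.4, the remaining dependence on $x$ is
$$\exp\big(x(a^2-\Lambda\partial_\Lambda\mathsf F)+x\nu_1+x^2\nu_2\big)=\exp(xu+x\nu_1+x^2\nu_2),\tag{5.4}$$
where $\nu_1,\nu_2$ have positive cohomological degree on the parameter space of $F$. On $P$ one has $a=m$.

*Step 3: components of small degree contribute zero.* Let $b=\deg E_1(M)\leq pD$ and $n=\chi(E_1(M))$. By (3.1), $P$ is empty for $b<-b_0$.

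If $|b|\leq b_0$, then $\alpha\cap[P]$ has dimension less than $n_0$. By (5.4), the contribution to $\Xi$ is $e^{xu_*}$ times a polynomial in $x$ of degree less than $N$, where $u_*=u|_{a=m}$. But $q$ vanishes at $a=m$, so $u_*$ is a root of $\delta$. Hence $Q(\partial_x,\Lambda m,\Lambda)$ annihilates this contribution.

*Step 4: the remaining components.* Let $b>b_0$, so that $H^2(E_1(M))=0$. As in Lemma 3.3, the stack of pairs $(E_1,s)$, with $s=0$ allowed, is étale over the stack of complexes $\mathbb G$. Property (V3) then expresses an integral over $[P]$ as the residue at $a=m$ of an integral over the flagged space of $E_1$, with the additional factor $1/e(R\Gamma(F(M))e^{a-m})$.

The class of that flagged space has dimension $d$. After multiplication by $\alpha$, only the part of the integrand of cohomological degree zero survives. By Lemmas 3.4 and 2.1, the contribution to $\Xi$ is
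$$w_b\,DT_{b,n}\operatorname*{Res}_{a=m}\,e^{xu}\,\Psi_{b,n}\,da,$$
where $w_b=1$ for $b<pD$ and $w_{pD}=\tfrac12$.

In K-theory $\Lambda^2\mathbb G=\mathrm{Sym}^2E_1-E_1(-M)$. Thus (5.2) and (3.3) give
$$\Psi_{b,n}=\Lambda^{-2\chi(F)}(2a)^{8\chi(F)+g}(m-a)^{-\chi(F(M))}(m+a)^{-\chi(F(-M))}\exp\int_X\Phi .$$
Here $\chi(F)=\mathrm{ch}_4(F)+c_2\gamma/12$ and $\chi(F(\pm M))=\chi(F)\pm\beta M+\gamma M^2/2$. Inserting (4.6), (4.4) and Lemma A.1 yields

$$\begin{aligned}\Psi_{b,n}&=\rho^g\varphi^{-c_2\gamma}\,q^{-\chi(F)}(\zeta^2/q)^{\beta M}\big(\Lambda\rho^{-4}\theta^4\zeta^2q^{-1/2}\big)^{\gamma M^2}\\&=\rho^g\varphi^{-c_2\gamma}\big(\Lambda\rho^{-4}\theta^4\big)^{\gamma M^2}q^{-n}\zeta^{2pb}.\end{aligned}$$

*Step 5: change of variables.* The contribution to $\mathcal R$ is $w_bDT_{b,n}$ times the iterated residue of
$$\Lambda^{2-\gamma M^2}Q(u,\Lambda m,\Lambda)\,\Psi_{b,n}\;da\,dm\,\frac{d\Lambda}\Lambda.$$
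By (A.4), this form is a fixed nonzero constant times
$$\Delta^{N+1}\varphi^{-c_2\gamma}q^{-n}\zeta^{2pb}\,\phi\;\frac{d\rho}\rho\frac{d\zeta}\zeta\frac{dq}q .$$

Its coefficient is a power series in $\zeta,\bar\zeta$ divided by a monomial. Up to a fixed sign, the iterated residue is the logarithmic constant term in the coordinates $(a,\zeta_0,\bar\zeta_0)$. The coordinates $(\rho,\zeta,\bar\zeta)$ differ from these by units, so they give the same constant term. Summing over $n$ gives
$$\sum_{b_0<b\leq pD}w_b\,\mathrm{CT}\big[\Delta^{N+1}f_b\,\phi_{-2pb}\big]=0.$$

The terms with $0\leq b\leq b_0$ vanish, since $n\leq n_0$ for them and $\phi$ has no negative powers of $q$. Finally, $f_{-b}=(-1)^gf_b$ by Lemma 3.4, and $\phi_{-r}=(-1)^g\phi_r$ by the parity of the weight. The last sum is therefore $\pm\frac12$ times (5.3). $\square$

### 5.3. Proof of Theorem 1.1

Periodicity in $b$ is Lemma 2.1. Let $\psi$ be any weakly holomorphic Jacobi form of index $D/2$ and weight $-8-g-12N$. By Lemma A.2, there are a large $p$ and a weak Jacobi form $\phi$ with $\psi=\mathrm{Tr}_{2p}\phi$. Proposition 5.1 then gives

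$$\sum_{b\bmod D}\mathrm{CT}\big[\Delta^{N+1}f_b\,\psi_b\big]=0.\tag{5.5}$$

The vectors $(\psi_b)$ are all the weakly holomorphic modular forms of weight $-\frac{17}2-g-12N$ for the dual of the Weil representation in (1.1) [EZ, §5].

Now use Serre duality on the modular curve, in the form given by Borcherds [Bo, Theorem 3.1]. Consider a vector of formal power series which is covariant under $\tau\mapsto\tau+1$ and under the centre. It is a holomorphic modular form of weight $k$ if its constant term pairing with every weakly holomorphic form of weight $2-k$ for the dual representation vanishes.

Enlarge $N$, if necessary, so that $\Delta^{N+1}f_b$ has no negative exponents. This does not affect Proposition 5.1. The exponents of $f_b$ lie in $b^2/2D+\mathbb Z$, and $f_{-b}=(-1)^gf_b$, which are the two covariance conditions. By (5.5), the vector $(\Delta^{N+1}f_b)$ is modular of weight $\frac{21}2+g+12N$.

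Hence $(f_b)$ converges and satisfies (1.1), with weight $g-\frac32$. The vector $(h_b)$ has weight $g-\frac32+\frac12c_2\gamma=\frac12(\gamma^2-3)$. Since $\alpha$ was arbitrary, the theorem follows. $\square$

*Proof of Corollary 1.2.* Part (i) is the case of projective $\mathcal B$. For (ii), divide the difference of two such forms by $\eta^{\gamma^2-3}$. The quotient has weight zero and a unitary multiplier system. If the stated terms agree, its norm is an invariant subharmonic function tending to zero at the cusp, so it vanishes. $\square$

## Appendix A. Results on elliptic functions

Let $\zeta=e^z$ and $\bar\zeta=q/\zeta$, and let a prime denote $\partial_z$ at fixed $q$. Put
$$\theta=(\zeta^{1/2}-\zeta^{-1/2})\prod_{n\geq1}\frac{(1-q^n\zeta)(1-q^n\zeta^{-1})}{(1-q^n)^2},\qquad \mathfrak z=\frac{\theta'}\theta,\qquad\wp=\frac{E_2}{12}-\mathfrak z'.$$
Then $\wp=\frac1{12}+\zeta+\bar\zeta+\cdots$ is a power series in $\zeta,\bar\zeta$. The Weierstrass equation, the duplication formula and the heat equation give

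$$\wp'''=12\wp\wp',\qquad\theta(2z)=-\wp'\theta^4,\qquad q\partial_q\wp'=\mathfrak z\wp''+\big(3\wp+\tfrac14E_2\big)\wp'.\tag{A.1}$$

### A.1. Uniformization

**Lemma A.1.** *In the notation of Theorem 4.2, there is a series $\zeta$ such that $\zeta/\zeta_0$, $\bar\zeta/\bar\zeta_0$ and $\rho/2a$ are units of $\mathbb Q[[\zeta_0,\bar\zeta_0]]$, and*

$$u=3\rho^2\wp,\qquad\Lambda=\rho^3\wp',\qquad\Lambda m=\tfrac12\rho^4\wp'',\tag{A.2}$$

$$\frac{m+a}{m-a}e^{-\mathsf F_{am}}=\frac{\zeta^2}q,\qquad\frac{e^{\mathsf F_{mm}}}{m^2-a^2}=\frac{\Lambda^2\theta^8\zeta^4}{\rho^8q},\tag{A.3}$$

$$da\,dm\,\frac{d\Lambda}\Lambda=\mathrm{const}\cdot\frac{\rho^8\Delta}{\Lambda^2}\,\frac{d\rho}\rho\frac{d\zeta}\zeta\frac{dq}q,\qquad \mathrm{const}\neq0.\tag{A.4}$$

*Proof.* The coefficient of $\Lambda^k$ in $\mathsf F$ is even in $a$, homogeneous of degree $2-3k$, and polynomial in $m$ of degree at most $k$. Hence $u/a^2$, $\rho/2a$ and the second derivatives of $\mathsf F$ are power series in $\zeta_0,\bar\zeta_0$. Moreover $\mathsf F_{mm}$ vanishes at $\zeta_0=\bar\zeta_0$.

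The last two equations of (A.2) have a unique solution $(\zeta,\bar\zeta)=(\zeta_0,\bar\zeta_0)+\cdots$. By Theorem 4.2 it uniformizes the point $(0,\Lambda)$ of (4.3). This gives the first equation and $\zeta\bar\zeta=q$. Since $q/q_0$ is a unit, so are $\zeta/\zeta_0$ and $\bar\zeta/\bar\zeta_0$.

Let $\mathsf V$ and $\mathsf C$ be the logarithms of the two left hand sides in (A.3). Differentiating the Euler identities for $\mathsf F_a$ and $\mathsf F_m$ gives

$$m\,d\mathsf V=\rho\,d\log\wp'-a\,d\log q,\qquad m\,d\mathsf C=a\,d\mathsf V+3\,du_m-u_m\,d\log\Lambda-2\,dm.\tag{A.5}$$

Use $(\rho,z,q)$ as coordinates. The first equation gives $\mathsf V'=2$, so $\mathsf V-\log(\zeta^2/q)$ depends only on $q$. It is odd under $a\mapsto-a$, which exchanges $\zeta$ and $\bar\zeta$. Therefore it vanishes.

The $d\log q$ component of the same equation, together with (A.1), gives
$$a=m(1+2\mathfrak z)+\rho\big(3\wp+\tfrac14E_2\big).$$
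The two linear equations
$$2u=\rho a+mu_m+3\Lambda u_\Lambda,\qquad u'=\rho a'+m'u_m+(2m/\rho)\Lambda u_\Lambda$$
then have the unique solution $u_m=-\rho(1+2\mathfrak z)$, $\Lambda u_\Lambda=-\rho^2\mathfrak z'$. Since $m'=6\rho\wp-2m^2/\rho$, the second equation of (A.5) becomes
$$\mathsf C'=4m/\rho+8\mathfrak z+4.$$

This is also the logarithmic $z$-derivative of the claimed right hand side. The ratio of the two sides thus depends only on $q$. At $\zeta=\bar\zeta$ the claim reduces to $\wp''\theta^4=2q^{-1/2}$, which is the derivative of the duplication formula. This proves (A.3).

For (A.4), let $g_2,g_3$ be the invariants of (4.3). The form $dg_2\,dg_3\,du$ is a nonzero constant multiple of $\Lambda^3\,du\,dm\,d\log\Lambda$. By Ramanujan's identities it is also such a multiple of $\Lambda\rho^9\Delta\,d\log\rho\,dz\,d\log q$. Now use $\partial u/\partial a=\rho$. $\square$

### A.2. Traces of weak Jacobi forms

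The ring $J$ of weak Jacobi forms is generated over $\mathbb C[E_4,E_6]$ by $\theta^2$, $\theta^2\wp$ and $\theta^4\wp'$, of indices $1,1,2$ [EZ, §9]. In particular a form of index $t$ is $\theta^{2t}$ times a polynomial in $\wp,\wp',\wp''$. The weakly holomorphic forms are the elements of $J[\Delta^{-1}]$.

For $\phi$ of index $n^2t$, averaging over the $n$-torsion translations gives a form $\psi(nz)$, with $\psi$ of index $t$ and of the same weight. Write $\psi=\mathrm{Tr}_n\phi$. In components,
$$\psi_b=\frac1n\sum_{\substack{b'\bmod 2nt\\ b'\equiv b\bmod 2t}}\phi_{nb'}.$$
The trace is transitive, and $\mathrm{Tr}_n(\psi(nz)\phi)=\psi\,\mathrm{Tr}_n\phi$.

**Lemma A.2.** *Every weakly holomorphic Jacobi form of positive index equals $\mathrm{Tr}_{2p}\phi$ for some weak Jacobi form $\phi$, whenever $p$ is even and sufficiently large.*

*Proof.* Graded by index, $\mathcal C=\mathrm{Proj}\,J$ is the Weierstrass family over $\mathrm{Spec}\,\mathbb C[E_4,E_6]$. Let $\mathcal C^\circ$ be the locus of smooth points of the fibres, and let $\mathfrak n\subset J_+$ be the ideal of its complement. This complement has codimension two, so $J$ is the section ring on $\mathcal C^\circ$ of twice the zero section.

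Doubling is an étale endomorphism $[2]$ of the group scheme $\mathcal C^\circ$, finite over $\Delta\neq0$. Its trace is a morphism of $\mathcal D$-modules
$$[2]_*\mathcal O_{\mathcal C^\circ}\longrightarrow\mathcal O_{\mathcal C^\circ}[\Delta^{-1}].$$
The image is not contained in $\mathcal O$, since a general point of a nodal fibre has only two of the four preimages.

The divisor $\Delta=0$ is irreducible, and it is locally the product of a cuspidal curve and a line. It is therefore a topological manifold, and its shifted constant sheaf is a simple perverse sheaf. By the Riemann–Hilbert correspondence, $\mathcal O[\Delta^{-1}]/\mathcal O$ is simple. Every nonzero submodule of $\mathcal O[\Delta^{-1}]$ contains $\mathcal O$. Thus the trace is surjective.

Fix $k\geq0$. For homogeneous $\chi\in\mathfrak n$, the set $\{\chi\neq0\}$ is affine and lies in $\mathcal C^\circ$, so $\Delta^{-k}$ is a trace there. Clearing denominators gives $\Delta^{-k}\chi^j\in\mathrm{Tr}_2J$ for some $j$. Hence
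$$\Delta^{-k}\mathfrak n^A\subset\mathrm{Tr}_2J\qquad\text{for some }A.$$

By the duplication formulas, $[2]^*\theta^2=\theta^8\wp'^2$ and $[2]^*(\theta^2\wp)=\theta^8(\wp''^2/4-2\wp\wp'^2)$. Both vanish on the singular locus $\wp'=\wp''=0$. So $[2]^*J_+\subset\mathfrak n$.

Let $\psi$ be weak of positive index. For large even $p$ one has $\psi(pz/2)\in J_+^A$, and hence $\psi(pz)\in\mathfrak n^A$. Therefore $\Delta^{-k}\psi(pz)=\mathrm{Tr}_2\phi$ with $\phi$ weak. Applying $\mathrm{Tr}_p$ gives $\Delta^{-k}\psi=\mathrm{Tr}_{2p}\phi$. $\square$
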